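\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Chat}{\widehat{\mathbb{C}}}
\newcommand{\Hyp}{\mathbb{H}^3}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\euc}{\mathrm{euc}}
\newcommand{\Ep}{\mathcal{E}}

\title{Nearly Fuchsian manifolds can have many minimal surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a quasi-Fuchsian manifold containing a closed surface with principal curvatures in $(-1,1)$ can have more than one minimal surface. The number of stable minimal surfaces isotopic to the given surface can grow exponentially with the genus while the curvature bound stays fixed. Thus Uhlenbeck's uniqueness theorem does not extend from almost Fuchsian to nearly Fuchsian manifolds. This strengthens the result of Nguyen, Schlenker and Seppi that the two classes differ.

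We also show that nearly Fuchsian manifolds can contain compressible stable minimal surfaces, and that a quasicircle spanning a disc with principal curvatures uniformly inside $(-1,1)$ can span infinitely many stable minimal discs.

The surfaces of small curvature are obtained by smoothing a maximum of conformal metrics, a method used by Ikonen and Pandey for the quasihyperbolic metric.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background and main results}
This paper concerns the number of closed minimal surfaces in a hyperbolic three-manifold. Let $S$ be a closed orientable surface of genus at least two. A complete hyperbolic manifold $M$ diffeomorphic to $S\times\R$ is \emph{quasi-Fuchsian} if it contains a nonempty compact convex set. By a \emph{fiber} of $M$ we mean an embedded surface isotopic to $S\times\{0\}$. Every quasi-Fuchsian manifold has a minimal fiber \cite{SY,FHS}.

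The manifold is \emph{almost Fuchsian} if it has a minimal fiber with principal curvatures in $(-1,1)$. Uhlenbeck \cite{Uhlenbeck} proved that this fiber is then the only closed minimal surface in $M$. Some hypothesis is needed here: Anderson \cite{Anderson} found quasi-Fuchsian manifolds with several minimal fibers, and Huang and Wang \cite{HW} found examples with arbitrarily many.

The curvature condition also makes sense for a fiber that is not minimal. One calls $M$ \emph{nearly Fuchsian} if some fiber has principal curvatures in $(-1,1)$; see \cite{ES}. This condition can be checked without solving the minimal surface equation. By the work of Epstein \cite{Epstein84,Epstein86}, it already gives a foliation of $M$ by equidistant surfaces and an explicit quasiconformal reflection in the limit set. The following statement was expected for about twenty years; see \cite{Andrews,Rubinstein} and the account in \cite{NSS}.

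\medskip

\textit{Deformation conjecture.} Every nearly Fuchsian manifold is almost Fuchsian.

\medskip

By Uhlenbeck's theorem, the conjecture would give a positive answer to the next question.

\medskip

\textit{Uniqueness problem.} Does every nearly Fuchsian manifold contain only one closed minimal surface?

\medskip

Nguyen, Schlenker and Seppi \cite{NSS} disproved the conjecture. They showed that $M$ is nearly Fuchsian as soon as it has a minimal fiber with principal curvatures in the closed interval $[-1,1]$. Such manifolds still have a unique closed minimal surface \cite{Uhlenbeck,HL}, so this does not decide the uniqueness problem, and we know of no earlier answer to it.

We show that the answer is negative.

\begin{theorem}\label{thm:main}
There are constants $\kappa_0<1$ and $c>0$ and quasi-Fuchsian manifolds $M_j\cong S_j\times\R$, with $|\chi(S_j)|\to\infty$, such that the following holds.
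\begin{enumerate}
\item $M_j$ has a fiber with principal curvatures in $[-\kappa_0,\kappa_0]$.
\item $M_j$ has at least $2^{c|\chi(S_j)|}$ distinct stable minimal fibers.
\end{enumerate}
\end{theorem}

A fiber of small curvature does not control the topology of the minimal surfaces either.

\begin{theorem}\label{thm:compressible}
Each $M_j$ contains a closed embedded stable minimal surface that is compressible.
\end{theorem}

\begin{remark}
The constant $\kappa_0$ cannot be arbitrarily small. If the principal curvatures of a fiber are close enough to zero, then the limit set is a $K$-quasicircle with $K$ close to one \cite{Epstein86}, and $M$ is almost Fuchsian by an estimate of Seppi \cite{Seppi}. We do not know the optimal $\kappa_0$ or the least genus for which uniqueness fails.
\end{remark}

Our last theorem concerns the asymptotic Plateau problem. Huang, Lowe and Seppi \cite{HLS} proved that a quasicircle spanning a minimal disc with principal curvatures in $[-1,1]$ spans no other minimal surface. Minimality of the disc cannot be dropped from their hypothesis, even under a strict curvature bound.

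\begin{theorem}\label{thm:plateau}
There is a quasicircle in $\partial_\infty\Hyp$ that spans a properly embedded disc with principal curvatures in $[-\kappa_0,\kappa_0]$ and also spans infinitely many properly embedded stable minimal discs.
\end{theorem}

\subsection{Outline of the manuscript}
Section~\ref{sec:conformal} recalls Epstein's correspondence, under which a surface of small curvature becomes a conformal metric at infinity for which a certain tensor $B$ is positive definite. Section~\ref{sec:minimal} collects the facts we need on minimal surfaces.

The main step is in Section~\ref{sec:sector}, where we construct such a metric on an annulus with a radial slit, however thin the annulus and the slit may be. The method comes from the proof by Ikonen and Pandey \cite{IP} that quasihyperbolic domains are $\mathrm{CAT}(2)$. They smooth a maximum of conformal densities and observe that the large second-order term created by the smoothing is a covariance with a favourable sign. What remains is a first-order loss. We apply this observation to $B$, and we absorb the loss by giving one of the densities a large weight.

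In Section~\ref{sec:proofs}, we pass to closed surfaces with a reflection group and prove Theorems~\ref{thm:main} and~\ref{thm:compressible}. The thin annulus and the thin slit each support a catenoid, and no fiber can avoid both. The use of such barriers and of groups generated by a necklace of circles is not new; we follow the strategy of \cite{Anderson,HW,HLS}. The new point is that it is compatible with a fiber of small curvature. Section~\ref{sec:consequences} contains Theorem~\ref{thm:plateau} and a consequence for foliations by constant mean curvature surfaces.

\section{Preliminaries on conformal geometry}\label{sec:conformal}

\subsection{Admissible metrics}
For a smooth conformal metric $g=e^{2F}g_{\euc}$ on an open subset of $\C$, set
\begin{equation}\label{eq:B}
B(g)=\Hess F-dF\otimes dF+\tfrac12|\nabla F|^2g_{\euc}.
\end{equation}
In higher dimensions, this expression is minus the Schouten tensor. Its traceless part is the Schwarzian tensor of Osgood and Stowe \cite{OS}. The conformal change formula for the Hessian gives
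\begin{equation}\label{eq:cocycle}
B(e^{2u}g)=B(g)+\Hess_g u-du\otimes du+\tfrac12|du|_g^2\,g.
\end{equation}
In particular, $B$ does not change when $g$ is multiplied by a constant. The tensor $|du|_g^2\,g$ depends only on the conformal class of $g$.

By \eqref{eq:B-invariant} below, $B$ commutes with all M\"obius transformations, including those that reverse orientation. It is therefore defined on open subsets of the Riemann sphere $\Chat$. The hyperbolic metric $h$ of a round disc satisfies $B(h)=h/2$.

\begin{definition}
A smooth conformal metric $g$ is \emph{admissible} if $B(g)$ is positive definite.
\end{definition}

\subsection{Epstein surfaces}
Let $\Hyp$ be the upper sheet of the unit hyperboloid in $\R^{3,1}$. We identify $\Chat$ with the projectivized light cone by means of
$$
\ell(z)=\Bigl(z,\ \frac{1-|z|^2}{2},\ \frac{1+|z|^2}{2}\Bigr).
$$
With $\ell_\infty=(0,0,-1,1)$, and with $i,j\in\{1,2\}$ denoting partial derivatives, we have
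$$
\langle\ell_i,\ell_j\rangle=\delta_{ij},\qquad
\ell_{ij}=\delta_{ij}\ell_\infty,\qquad
\langle\ell,\ell_\infty\rangle=-1.
$$
The vectors $\ell$ and $\ell_\infty$ are null and orthogonal to the $\ell_i$.

Given $g=e^{2F}g_{\euc}$, put
$$
\varphi=e^F\ell,\qquad
\psi=e^{-F}\Bigl(\ell_\infty+\sum_iF_i\ell_i+\tfrac12|\nabla F|^2\ell\Bigr).
$$
Then $\varphi$ is the unique lift to the future light cone that induces the metric $g$, and $\psi$ is the unique null vector with $\langle\psi,\varphi\rangle=-1$ and $\langle\psi,d\varphi\rangle=0$. Both maps are thus natural under M\"obius transformations. Differentiating $\varphi$ twice gives
\begin{equation}\label{eq:B-invariant}
\langle\psi_i,\varphi_j\rangle=-\langle\psi,\varphi_{ij}\rangle=B(g)_{ij}.
\end{equation}
Since $d\psi$ is orthogonal to $\varphi$ and $\psi$, it follows that $d\psi=d\varphi\circ\widehat B$, where $\widehat B=g^{-1}B(g)$.

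The next statement is due to Epstein \cite{Epstein84,Epstein86}. We include the short proof. Our sign convention is that spheres have positive principal curvatures with respect to the outer normal.

\begin{proposition}\label{prop:epstein}
Let $g$ be a complete conformal metric on a domain $U\subset\Chat$, and suppose that the eigenvalues $b_1,b_2$ of $\widehat B$ lie in $[b,1/b]$ for some $b\in(0,1]$. Then
$$
\Ep(z,t)=\frac{e^t\varphi(z)+e^{-t}\psi(z)}{\sqrt2}
$$
is a diffeomorphism from $U\times\R$ onto $\Hyp$ with the following properties.
\begin{enumerate}
\item It commutes with every M\"obius transformation preserving $U$ and $g$.
\item The principal curvatures of $\Ep(U\times\{t\})$ with respect to $\partial_t$ are
\begin{equation}\label{eq:principal}
\frac{e^{2t}-b_i}{e^{2t}+b_i},\qquad i=1,2.
\end{equation}
\item Locally uniformly, $\Ep(z,t)\to z$ as $t\to+\infty$ and $\Ep(z,t)\to z^*\coloneqq[\psi(z)]$ as $t\to-\infty$. The map $z\mapsto z^*$ is a local diffeomorphism.
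\end{enumerate}
\end{proposition}

\begin{proof}
The vector $\nu=\partial_t\Ep=(e^t\varphi-e^{-t}\psi)/\sqrt2$ is a unit normal of the level surfaces. Along $U$ we have
$$
\sqrt2\,d\Ep=d\varphi\circ(e^t+e^{-t}\widehat B),\qquad
\sqrt2\,d\nu=d\varphi\circ(e^t-e^{-t}\widehat B).
$$
This gives (2). It also shows that the pullback of the hyperbolic metric is at least $dt^2+2bg$, and is therefore complete. Hence $\Ep$ is a covering map, and so a diffeomorphism. Property (1) follows from the naturality of $\varphi$ and $\psi$. Property (3) follows from the formula for $\Ep$ and the invertibility of $\widehat B$.
\end{proof}

\section{Preliminaries on minimal surfaces}\label{sec:minimal}

\subsection{Least area surfaces}
Let $X$ be a compact connected three-dimensional submanifold with corners of an orientable Riemannian three-manifold. We say that $X$ is \emph{mean convex} if its boundary consists of finitely many smooth faces, meeting transversally at interior angles less than $\pi$, whose mean curvature vectors vanish or point into $X$. This is the barrier condition of Meeks and Yau \cite{MY}.

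\begin{theorem}\label{thm:least-area}
Let $X$ be mean convex, and suppose that no component of $\partial X$ is a smooth minimal surface.
\begin{enumerate}
\item Suppose that $X$ is irreducible and contains no closed one-sided surface. Then every closed embedded incompressible surface of positive genus in $\operatorname{int}X$ is isotopic in $X$ to a stable minimal surface in $\operatorname{int}X$.
\item If $H_2(X;\mathbb Z)\neq0$, then $\operatorname{int}X$ contains a closed embedded stable minimal surface.
\end{enumerate}
\end{theorem}

Part (1) is obtained by minimizing area in an isotopy class; see \cite{MSY} and \cite[Theorem~5.1 and Section~6]{HS}. Part (2) is obtained by minimizing area in a homology class \cite{Federer}. In both cases, the maximum principle keeps the minimizer away from $\partial X$.

\subsection{Catenoids}
From now on we use the upper half-space model of $\Hyp$. For $A\subset\Hyp$, we write $\overline A$ for the closure in $\Hyp\cup\Chat$.

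There is a properly embedded minimal annulus in $\Hyp$ that is invariant under the rotations about a geodesic, is disjoint from that geodesic, and is asymptotic to two disjoint circles \cite{dCD,Gomes}. We fix one such catenoid. We normalize it so that its axis joins $0$ to $\infty$ and the two circles are $|z|=1/R$ and $|z|=R$, where $R>1$.

Let $T$ be the component of its complement that contains the axis. Then
\begin{equation}\label{eq:ideal-discs}
\overline T\cap\Chat=\{|z|\leq1/R\}\cup\{|z|\geq R\}\cup\{\infty\}.
\end{equation}
We call any isometric image of $T$ a \emph{solid catenoid}. The images of the two round discs in \eqref{eq:ideal-discs} are its \emph{ideal discs}.

\begin{lemma}\label{lem:halfspace}
If a closed round disc $D\subset\Chat$ misses the ideal discs of a solid catenoid, then the closed half-space bounded by $D$ misses the closure of the solid catenoid.
\end{lemma}

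\begin{proof}
Shrink $D$ to a point through nested round discs. The half-spaces over the small discs miss the closure. If the claim failed, there would be a first half-space touching it as the discs grow back to $D$. The contact cannot occur in $\Chat$. It would thus be a one-sided tangency of a totally geodesic plane with the catenoid, contrary to the maximum principle.
\end{proof}

\section{Admissible metrics on slit annuli}\label{sec:sector}

For $L>0$ and $0<\alpha<\pi/2$, consider the slit annulus
$$
\Omega=\{e^{s+i\theta}\colon |s|<L,\ \alpha<\theta<2\pi-\alpha\}.
$$
It has four sides and four corners. Each side lies on a circle of $\Chat$, which we call a \emph{side circle}. We say that a side circle is \emph{active} at $\xi\in\partial\Omega$ if $\xi$ belongs to the corresponding closed side. Thus two side circles are active at a corner, and one is active at every other boundary point.

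In this section we establish the following.

\begin{theorem}\label{thm:sector}
For all $L$ and $\alpha$, the domain $\Omega$ carries an admissible metric $g$ with the following symmetry. Every $\xi\in\partial\Omega$ has a neighbourhood $V$ such that, if $D\subset V$ is a closed round disc and $\partial D$ is orthogonal to the side circles active at $\xi$, then the inversion in $\partial D$ preserves $g$ near $\Omega\cap\partial D$.
\end{theorem}

We work in the coordinates $(s,\theta)$ and use the notation
$$
g_0=ds^2+d\theta^2,\qquad I=(\alpha,2\pi-\alpha),\qquad \sigma=L-|s|.
$$
Since $g_0=|z|^{-2}g_{\euc}$, formula \eqref{eq:B} gives
\begin{equation}\label{eq:cylinder}
B(g_0)=\tfrac12(ds^2-d\theta^2).
\end{equation}
We also put $h=g_0/\sinh^2\sigma$. For $s<0$, this is the hyperbolic metric of the round disc $\{|z|>e^{-L}\}\cup\{\infty\}$. For $s>0$, it is the hyperbolic metric of $\{|z|<e^L\}$. In particular, $h$ is the maximum of these two metrics.

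\subsection{The smooth maximum}
Fix a smooth convex function $\eta\colon\R\to\R$ with $\eta(t)=0$ for $t\leq-1$ and $\eta(t)=t$ for $t\geq1$. For conformal metrics $g_1$ and $g_2=e^{2u}g_1$, define
$$
g_1\vee g_2=e^{2\eta(u)}g_1.
$$
This metric equals $g_1$ where $u\leq-1$ and $g_2$ where $u\geq1$. It is preserved by every conformal map that preserves both $g_1$ and $g_2$.

\begin{lemma}[Covariance identity]\label{lem:covariance}
Let $\lambda=\eta'(u)\in[0,1]$. Wherever $g_1$ and $g_2$ are smooth,
\begin{equation}\label{eq:covariance}
\begin{aligned}
B(g_1\vee g_2)={}&(1-\lambda)B(g_1)+\lambda B(g_2)-\tfrac12\lambda(1-\lambda)|du|_{g_1}^2\,g_1\\
&+\bigl(\eta''(u)+\lambda(1-\lambda)\bigr)\,du\otimes du.
\end{aligned}
\end{equation}
The last term is positive semidefinite.
\end{lemma}

\begin{proof}
Two applications of \eqref{eq:cocycle} give
\begin{align*}
B(g_1\vee g_2)&=B(g_1)+\lambda\Hess_{g_1}u+\bigl(\eta''(u)-\lambda^2\bigr)du\otimes du+\tfrac12\lambda^2|du|^2_{g_1}g_1,\\
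B(g_2)&=B(g_1)+\Hess_{g_1}u-du\otimes du+\tfrac12|du|^2_{g_1}g_1.
\end{align*}
Subtract $\lambda$ times the second identity from the first.
\end{proof}

\begin{remark}
For $\eta(t)=\beta^{-1}\log(1+e^{\beta t})$, the same formula produces the density $(\rho_1^\beta+\rho_2^\beta)^{1/\beta}$ used in \cite{IP}. The last term of \eqref{eq:covariance} is then $\beta+1$ times their covariance tensor $\lambda(1-\lambda)\,du\otimes du$. We truncate $\eta$ because we need the metric to be exactly symmetric near $\partial\Omega$.

The negative term in \eqref{eq:covariance} cannot be ignored. The smooth maximum of the two hyperbolic metrics defining $h$ is not admissible: if $\eta'(0)=1/2$, it has $B(\partial_\theta,\partial_\theta)=-1/2$ on the arc $s=0$. We shall cover this arc with a third metric.
\end{remark}

\subsection{The geometry of the smooth maximum}
The proof of Theorem~\ref{thm:sector} has two steps. The first is a metric on the whole sector $\{\theta\in I\}$.

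\begin{proposition}\label{prop:wedge}
There are a smooth function $f\colon I\to\R$ and constants $\delta\in(0,1/2]$ and $c_0>0$ such that $g_1=e^{2f(\theta)}g_0$ satisfies
\begin{equation}\label{eq:wedge}
B(g_1)\geq\delta(1+f'^2)g_0
\qquad\text{and}\qquad
e^{2f}\geq c_0(1+f'^2).
\end{equation}
For $\theta$ near either endpoint of $I$, the metric $g_1$ is a constant multiple of the hyperbolic metric of a half-plane bounded by the corresponding side circle.
\end{proposition}

The second step combines a large multiple of $g_1$ with $h$.

\begin{proposition}\label{prop:weight}
If $a>0$ is large enough, then $g=(e^{2a}g_1)\vee h$ is a smooth admissible metric on $\Omega$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:sector}]
Let $g$ be as in Proposition~\ref{prop:weight}. Near an interior point of a circular side, $h$ blows up while $g_1$ stays bounded, so $g=h$ there. Near an interior point of a radial side, the roles are reversed and $g=e^{2a}g_1$. In both cases, $\Omega$ agrees locally with a round disc bounded by the active side circle, and $g$ is a constant multiple of the hyperbolic metric of that disc. Near a corner, $\Omega$ agrees with the intersection of two round discs, and $g$ is the smooth maximum of constant multiples of their hyperbolic metrics.

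An inversion in a circle orthogonal to the boundary of a round disc preserves the disc and its hyperbolic metric. The required symmetry follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wedge}]
The interval $I$ has length less than $2\pi$. Hence there is a diffeomorphism $\vartheta\colon I\to(-\pi/2,\pi/2)$ with $\vartheta'>1/2$ everywhere and $\vartheta'=1$ near both endpoints. Choose $f$ with $f'=\tan\vartheta$, so that $f''=\vartheta'(1+f'^2)$. By \eqref{eq:cocycle} and \eqref{eq:cylinder},
\begin{align*}
B(g_1)&=\tfrac12(1+f'^2)\,ds^2+\bigl(f''-\tfrac12f'^2-\tfrac12\bigr)d\theta^2\\
&=(1+f'^2)\Bigl(\tfrac12\,ds^2+\bigl(\vartheta'-\tfrac12\bigr)d\theta^2\Bigr).
\end{align*}
This gives the first inequality in \eqref{eq:wedge} with $\delta=\min\vartheta'-1/2$.

Near $\alpha$ we have $f'=-\cot(\theta-\alpha)$. Thus $e^{f}$ is a constant multiple of $1/\sin(\theta-\alpha)$, and $g_1$ is a constant multiple of the hyperbolic metric of the half-plane $\{\alpha<\theta<\alpha+\pi\}$. The other endpoint is symmetric. In particular, the positive function $e^{2f}/(1+f'^2)$ is constant near each endpoint, which gives the second inequality.
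\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:weight}]
Choose $a$ so that
\begin{equation}\label{eq:choice-a}
c_0e^{2a-2}>\max\Bigl\{\frac1{4\delta^2},\ \frac1{\sinh^2L}\Bigr\}.
\end{equation}
We have $h=e^{2u}(e^{2a}g_1)$ with $u=-\log\sinh\sigma-f-a$. By \eqref{eq:wedge} and \eqref{eq:choice-a}, $u<-1$ on the arc $s=0$. Hence $g=e^{2a}g_1$ near this arc, and $g$ is smooth and admissible there.

Away from the arc,
$$
B(h)=\frac{g_0}{2\sinh^2\sigma},\qquad
|du|_{g_0}^2=\frac1{\sinh^2\sigma}+1+f'^2.
$$
We discard the last term of \eqref{eq:covariance} and use \eqref{eq:wedge}. This gives
\begin{equation}\label{eq:key}
B(g)\geq\Bigl[\frac{\lambda^2}{2\sinh^2\sigma}+(1-\lambda)\Bigl(\delta-\frac\lambda2\Bigr)(1+f'^2)\Bigr]g_0.
\end{equation}
If $\lambda<2\delta$, the bracket is positive.

Suppose that $\lambda\geq2\delta$. Then $\lambda>0$, so $u>-1$ and
$$
\frac1{\sinh^2\sigma}>e^{2a-2}e^{2f}>\frac{1+f'^2}{4\delta^2}.
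$$
The first summand of the bracket in \eqref{eq:key} therefore exceeds $(1+f'^2)/2$, while the second is at least $-(1+f'^2)/8$. So the bracket is positive in this case as well.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and \ref{thm:compressible}}\label{sec:proofs}

\subsection{Two linked catenoids}\label{subsec:linked}
Let $T_-=T$ be the solid catenoid in \eqref{eq:ideal-discs}, and put $L=\frac12\log R$. For $\tau>0$, let $T_+$ be the image of $T$ under the isometry extending
$$
z\longmapsto1+i\tau\,\frac{1+z}{1-z}.
$$
This map sends the unit circle to the extended real line. Hence the ideal discs of $T_+$ miss the real line, and the axis of $T_+$ joins $1+i\tau$ to $1-i\tau$.

Since $1\notin\overline T$, the set $\overline T_+$ is bounded in the Euclidean sense and shrinks to the point $1$ as $\tau\to0$. We fix $\tau$ so small that $\overline T_+\cap\overline T_-=\emptyset$ and the ideal discs of $T_+$ lie in the annulus $e^{-L}<|z|<e^L$. We then fix $\alpha$ so small that these discs lie in the slit annulus $\Omega$. Finally, we equip $\Omega$ with the metric $g$ of Theorem~\ref{thm:sector}.

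Let $J_-=[0,\infty]$ be the closed positive real half-line. Let $J_+$ be the arc of the circle $|z|=|1+i\tau|$ that joins $1+i\tau$ to $1-i\tau$ through the negative real axis. Denote by $K_\pm$ the union of $J_\pm$ and the ideal discs of $T_\pm$. These sets are compact, and
$$
K_+\subset\Omega,\qquad K_-\subset\Chat\setminus\overline\Omega.
$$
Let $C_\pm$ be the closed curve formed by $J_\pm$ and the axis of $T_\pm$.

\begin{lemma}\label{lem:link}
The curve $C_-$ is not null-homotopic in $(\Hyp\cup\Chat)\setminus C_+$.
\end{lemma}

\begin{proof}
The curve $C_-$ bounds the vertical quarter-plane over $J_-$. The arc $J_+$ misses this quarter-plane, and the axis of $T_+$ crosses it once, transversally, above the point $1$. So the two curves have linking number $\pm1$ in $\R^3\cup\{\infty\}$.
\end{proof}

\subsection{The reflection group}
We next cover $\partial\Omega$ by a necklace that is adapted to $g$.

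\begin{lemma}\label{lem:necklace}
There are closed round discs $D_1,\dots,D_p$, with $p\geq5$ and indices modulo $p$, such that the following holds.
\begin{enumerate}
\item Their interiors cover $\partial\Omega$, and the discs miss $K_+\cup K_-$.
\item The circles $\partial D_j$ and $\partial D_{j+1}$ meet orthogonally, and nonconsecutive discs are disjoint.
\item The inversion in $\partial D_j$ preserves $g$ near $\Omega\cap\partial D_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
A M\"obius transformation turns the two side circles active at a corner into lines through the origin. So there are arbitrarily small discs around the corner whose boundaries are orthogonal to both circles. Choose four such discs, one at each corner. We take them so small that they are disjoint, miss $K_\pm$, satisfy (3), and meet only the two sides adjacent to their corner.

Consider one side. Apply a M\"obius transformation that takes its side circle to the real line and keeps the side and its two corner discs bounded. These discs then have real centres $x_0<x_1$ and radii $R_0,R_1$ with $R_0+R_1<x_1-x_0$. For each integer $N\geq1$, there is a unique $r>0$ with
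$$
\sqrt{R_0^2+r^2}+\sqrt2\,Nr+\sqrt{R_1^2+r^2}=x_1-x_0.
$$
Take the discs of radius $r$ centred at
$$
x_0+\sqrt{R_0^2+r^2}+\sqrt2\,kr,\qquad k=0,\dots,N.
$$
Together with the two corner discs, they form a chain whose interiors cover the side. Consecutive circles of the chain are orthogonal. Nonconsecutive discs are disjoint because $\sqrt2>1$.

As $N\to\infty$, the new discs shrink towards the compact part of the side that lies between the corner discs. These four compact arcs are pairwise disjoint and contain no corner. Hence, for large $N$, properties (1) and (2) hold, and (3) follows from Theorem~\ref{thm:sector}.
\end{proof}

The complement of the necklace has two components $P_+\subset\Omega$ and $P_-\subset\Chat\setminus\overline\Omega$. Each is a circular $p$-gon with right angles, and $K_\pm\subset P_\pm$.

Let $Q\subset\Hyp$ be the complement of the open half-spaces bounded by the discs $D_j$. This is a convex polyhedron with right dihedral angles, and $\overline Q\cap\Chat=\overline P_+\cup\overline P_-$. Let $W$ be the group generated by the reflections in its faces. We use the following classical consequences of Poincar\'e's polyhedron theorem; see \cite[Chapter~IV]{Maskit}.

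The group $W$ is discrete, it has $Q$ as a fundamental domain, and it is isomorphic to the reflection group of a right-angled hyperbolic $p$-gon. Its domain of discontinuity is the disjoint union of the open sets
$$
U_\pm=\bigcup_{\gamma\in W}\gamma\overline P_\pm.
$$
Each of them is tiled in the same way as the hyperbolic plane is tiled by that $p$-gon. In particular, $U_+$ and $U_-$ are topological discs on which $W$ acts properly and cocompactly.

We extend $g|_{\overline P_+}$ to a $W$-invariant metric on $U_+$, again denoted by $g$. By Lemma~\ref{lem:necklace}(3), the extension agrees with the original metric in a neighbourhood of $\overline P_+$. This includes the vertices, near which the original metric is invariant under both reflections. Thus the extension is smooth and admissible. By cocompactness, it is complete and the eigenvalues of $\widehat B$ lie in some interval $[b,1/b]$.

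Proposition~\ref{prop:epstein} now gives a $W$-equivariant diffeomorphism $\Ep\colon U_+\times\R\to\Hyp$. By \eqref{eq:principal}, the principal curvatures of $\Ep(U_+\times\{0\})$ are bounded in absolute value by
\begin{equation}\label{eq:kappa0}
\kappa_0=\frac{1-b}{1+b}<1.
\end{equation}

\begin{lemma}\label{lem:product}
The map $\Ep$ extends to a $W$-equivariant homeomorphism
$$
U_+\times[-\infty,\infty]\longrightarrow\Hyp\cup U_+\cup U_-.
$$
It takes $\overline P_+\times[-\infty,\infty]$ onto $\overline Q$ and $U_+\times\{\pm\infty\}$ onto $U_\pm$.
\end{lemma}

\begin{proof}
Extend $\Ep$ continuously by Proposition~\ref{prop:epstein}(3). A reflection in $W$ fixes $\Ep(z,t)$ if and only if it fixes $z$. Hence $\Ep(P_+\times\R)$ is the interior of a tile $\gamma Q$. Its closure contains $P_+$, so the tile is $Q$.

It follows that $\overline P_+\cup(\overline P_+)^*=\overline P_+\cup\overline P_-$. Since $(\overline P_+)^*$ is connected, it equals $\overline P_-$. Thus $z\mapsto z^*$ is an equivariant local diffeomorphism from $U_+$ to $U_-$. By cocompactness it is a covering map, and hence a diffeomorphism.

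The extension is therefore a continuous equivariant bijection. It is a homeomorphism because $W$ acts properly and cocompactly on both spaces.
\end{proof}

\subsection{The main result}\label{subsec:main}
Let $\Gamma\subset W$ be a torsion-free orientation-preserving subgroup of finite index $m$, and put
$$
M=\Hyp/\Gamma,\qquad S=U_+/\Gamma.
$$
We identify $M$ with $S\times\R$ by means of $\Ep$. By \eqref{eq:principal}, the compact set $S\times[-t,t]$ has strictly convex boundary for all large $t$. Hence $M$ is quasi-Fuchsian. The fiber $S\times\{0\}$ has principal curvatures in $[-\kappa_0,\kappa_0]$. The surface $S$ is tiled by $m$ right-angled $p$-gons, so
\begin{equation}\label{eq:euler}
|\chi(S)|=\frac{m(p-4)}4.
\end{equation}

By Lemma~\ref{lem:halfspace}, the sets $\overline T_\pm$ lie in $\overline Q$ and miss the closures of its faces. In the coordinates of Lemma~\ref{lem:product}, they are compact sets with
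\begin{equation}\label{eq:position}
\overline T_-\subset P_+\times[-\infty,\infty),\qquad
\overline T_+\subset P_+\times(-\infty,\infty].
\end{equation}
Each of the $m$ tiles of $M$ thus contains embedded copies $T^i_-$ and $T^i_+$ of the two solid catenoids. These $2m$ sets have disjoint closures.

\begin{proposition}\label{prop:obstruction}
For each $i$, every fiber of $M$ meets $T^i_-\cup T^i_+$.
\end{proposition}

\begin{proof}
Suppose that a fiber $\Sigma$ misses both sets. It cuts $S\times[-\infty,\infty]$ into two pieces, each homeomorphic to the product of $S$ with an interval. Its preimage $\widetilde\Sigma$ therefore separates $\Hyp\cup U_+\cup U_-$ into two simply connected sets $Y_+\supset U_+$ and $Y_-\supset U_-$. After applying an element of $W$, we may assume that $\widetilde\Sigma$ misses $T_-$ and $T_+$.

The curve $C_\pm$ then misses $\widetilde\Sigma$ and meets $U_\pm$, so it lies in $Y_\pm$. Hence $C_-$ is null-homotopic in $Y_-$, which is disjoint from $C_+$. This contradicts Lemma~\ref{lem:link}.
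\end{proof}

\begin{proposition}\label{prop:existence}
For every $\varepsilon\in\{-,+\}^m$, there is a stable minimal fiber $\Sigma_\varepsilon$ of $M$ that misses $T^i_{\varepsilon_i}$ for all $i$.
\end{proposition}

\begin{proof}
By \eqref{eq:position}, the closure of $T^i_{\varepsilon_i}$ projects to a compact subset of the $i$th open tile of $S$. Its height is bounded above if $\varepsilon_i=-$ and bounded below if $\varepsilon_i=+$. So there is a smooth function on $S$ whose graph $\Sigma$ misses all these closures. This graph is a fiber.

Choose $t$ so large that $\Sigma\subset S\times(-t,t)$ and $S\times[-t,t]$ has strictly convex boundary. By Sard's theorem, we may assume that this boundary is transverse to all the catenoids. Let $X$ be the component of
$$
\bigl(S\times[-t,t]\bigr)\setminus\bigcup_{i=1}^mT^i_{\varepsilon_i}
$$
that contains $\Sigma$. We verify the hypotheses of Theorem~\ref{thm:least-area}(1).

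The set $X$ is mean convex, since its faces are strictly convex or minimal and they meet transversally at interior angles less than $\pi$. A component of $\partial X$ that is a smooth minimal surface would be a closed surface inside a catenoid, which is impossible. A sphere in $\operatorname{int}X$ bounds a ball in $M$. Each removed solid catenoid and each removed end is connected, unbounded and disjoint from the sphere, so it misses the ball. Thus the ball lies in $X$, and $X$ is irreducible. There is no closed one-sided surface in $X$, because $M$ embeds smoothly in $\R^3$. Finally, $\Sigma$ is incompressible in $M$ and hence in $X$.

Theorem~\ref{thm:least-area}(1) gives a stable minimal surface in $\operatorname{int}X$ that is isotopic to $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $\varepsilon_i\neq\varepsilon'_i$ and $\Sigma_\varepsilon=\Sigma_{\varepsilon'}$, then this fiber misses both $T^i_-$ and $T^i_+$, contrary to Proposition~\ref{prop:obstruction}. So $M$ has at least $2^m$ distinct stable minimal fibers. By \eqref{eq:euler}, we have $m=c|\chi(S)|$ with $c=4/(p-4)$.

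The group $W$ has a torsion-free orientation-preserving subgroup of finite index by Selberg's lemma. This subgroup is a surface group, so it has subgroups $\Gamma_j$ of finite index tending to infinity. The constants $c$ and $\kappa_0$ do not depend on $j$. The manifolds $M_j=\Hyp/\Gamma_j$ have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:compressible}]
Let $M=M_j$. Choose $t$ large, with the same convexity and transversality as in the proof of Proposition~\ref{prop:existence}, and remove all $2m$ solid catenoids from $S\times[-t,t]$. Call the resulting set $X$.

By \eqref{eq:position}, if $t$ is large enough, the sets
$$
\bigl(S\times(-\infty,-t]\bigr)\cup\bigcup_iT^i_-
\qquad\text{and}\qquad
\bigl(S\times[t,\infty)\bigr)\cup\bigcup_iT^i_+
$$
have disjoint closures in $M$. The boundary of the first set is then a cycle in $X$ that is homologous in $M$ to a fiber. So some component of $X$ has nonzero second homology. As before, this component is mean convex and has no smooth minimal boundary component.

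By Theorem~\ref{thm:least-area}(2), it contains a connected closed embedded stable minimal surface. This surface is not a sphere, since $M$ is hyperbolic, and it is not a fiber, by Proposition~\ref{prop:obstruction}. Every closed incompressible surface in $S\times\R$ is a fiber \cite{Waldhausen}. Hence the surface is compressible.
\end{proof}

\section{Consequences of Theorem~\ref{thm:main}}\label{sec:consequences}

\subsection{The asymptotic Plateau problem}
All the manifolds $M_j$ come from subgroups of the same group $W$. Thus they share one limit set $\Lambda$, which is a quasicircle.

\begin{proof}[Proof of Theorem~\ref{thm:plateau}]
The preimage in $\Hyp$ of a fiber of $M_j$ is a properly embedded disc with asymptotic boundary $\Lambda$. In particular, $\Lambda$ spans the disc $\Ep(U_+\times\{0\})$, whose principal curvatures lie in $[-\kappa_0,\kappa_0]$ by \eqref{eq:kappa0}.

The preimage of a stable minimal fiber is stable, because the positive first eigenfunction of the Jacobi operator lifts to it \cite{FS}. Distinct fibers of $M_j$ have distinct preimages. Hence $\Lambda$ spans at least $2^{c|\chi(S_j)|}$ stable minimal discs for every $j$.
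\end{proof}

\subsection{Foliations by constant mean curvature surfaces}
A conjecture attributed to Thurston states that every almost Fuchsian manifold is foliated by closed surfaces of constant mean curvature. Choudhury, Mazzoli and Seppi \cite{CMS} constructed such foliations near the Fuchsian locus, with mean curvature increasing along the foliation. Our examples are not almost Fuchsian and say nothing about the conjecture itself. They do show that the monotone statement fails in the larger class.

\begin{corollary}
None of the nearly Fuchsian manifolds $M_j$ admits a proper submersion $v\colon M_j\to\R$ whose level sets have constant mean curvature $H(v)$ with respect to $\nabla v$, with $H$ strictly increasing.
\end{corollary}

\begin{proof}
Suppose that $v$ exists, and let $\Sigma$ be a minimal fiber. Comparing $\Sigma$ with the level sets that touch it from above and from below gives
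$$
H\bigl(\max_\Sigma v\bigr)\leq0\leq H\bigl(\min_\Sigma v\bigr).
$$
Hence $v$ is constant on $\Sigma$, and its value is the unique zero of $H$. The level sets of $v$ are connected, since $M_j$ is connected and $v$ is a locally trivial fibration over $\R$. So $M_j$ has only one minimal fiber, which contradicts Theorem~\ref{thm:main}.
\end{proof}

\end{document}
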